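# Conservative Hénon maps and the interior of the bifurcation locus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Newhouse theorem for conservative holomorphic maps of complex surfaces. A quadratic homoclinic tangency which unfolds in a conservative holomorphic family is accumulated by open sets of parameters with robust tangencies. In particular, stability is not dense in the complex area-preserving Hénon family $(X,Y)\mapsto(X^2+c-Y,X)$. The proof uses horseshoes whose stable and unstable Cantor sets consist of rows of small pieces, and can correct their own relative position. We find such a horseshoe for the parabolic Hénon map, with rows indexed by primitive periods of an elliptic function.

**Contents.** 1. Introduction. 2. Tangencies between the leaves of a correcting grid. 3. Properties of the parabolic Hénon map. 4. Perturbations of the parabolic Hénon map. 5. Proof of the main result.

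## 1 Introduction

### 1.1 Context

Newhouse [N] proved that a homoclinic tangency of a dissipative diffeomorphism of a real surface is accumulated by open sets of maps in which tangencies cannot be removed. The area-preserving case needed other ideas. For one-parameter families it was settled almost thirty years later by Duarte [Du].

Nothing of this kind happens for rational maps in one complex variable, where stability is always dense. In two variables, Buzzard [Bu] constructed robust tangencies for polynomial automorphisms of $\mathbb C^2$. He used Runge approximation, so the degree is large and unknown. Biebler [B2] later reached low degrees in $\mathbb C^3$.

For dissipative maps of complex surfaces there is now a general picture. Dujardin and Lyubich [DL] showed that tangencies are dense in the bifurcation locus of moderately dissipative families of Hénon maps. Avila, Lyubich and Zhang [ALZ] have announced that unfolding a quadratic tangency of a dissipative saddle always produces robust tangencies, and in particular that these exist in degree 2. See [D2] for consequences of this announcement and [D1] for a survey.

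As far as we know, the conservative case has remained open. It presents two difficulties. First, the return maps near a dissipative tangency converge to the polynomials $z^2+c$, so that one-dimensional dynamics can supply large hyperbolic sets. Near a conservative tangency the limit remains two-dimensional. Second, Duarte's argument rests on the gap lemma for thick Cantor subsets of $\mathbb R$. An arbitrarily small imaginary translation separates two such sets, so the argument gives no open set of complex parameters.

### 1.2 Main result

Let $(f_\lambda)$ be a holomorphic family of injective holomorphic maps from an open subset of a complex surface into that surface. We call it *conservative* if $f_\lambda^*\varpi=b\,\varpi$ for a nowhere vanishing holomorphic 2-form $\varpi$ and a constant $b$ with $|b|=1$. Its *bifurcation locus* is the closure of the set of parameters at which a non-constant multiplier of a periodic point has modulus 1.

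A *homoclinic tangency* is a tangency between $W^s(p)$ and $W^u(p)$, where $p$ is a saddle periodic point. It is *non-persistent* if the two local pieces of these manifolds do not stay tangent for all nearby parameters.

A map $f$ has a *robust tangency* if there are a transitive hyperbolic set $\Lambda$ and a relatively compact open set $V$ with the following property. For every holomorphic map close enough to $f$ on $V$, a stable manifold and an unstable manifold of the continuation of $\Lambda$ have a quadratic tangency.

A *Newhouse domain* is a non-empty open set of parameters on which every map has a robust tangency, and in which non-persistent quadratic homoclinic tangencies are dense.

**Theorem.** *In a conservative holomorphic family, every parameter with a non-persistent quadratic homoclinic tangency lies in the closure of a Newhouse domain. In particular, it lies in the closure of the interior of the bifurcation locus.*

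One complex parameter is enough, and there is no assumption on the speed of the unfolding. We make no claim about degenerate tangencies, or about the density of quadratic ones in the bifurcation locus.

Let $\mathcal H_{d,b}$ be the family of Hénon maps $(X,Y)\mapsto(p(X)-bY,X)$ with $\deg p=d$. Put
$$F_c(X,Y)=(X^2+c-Y,\;X).$$

**Corollary.**

1. *The family $(F_c)_{c\in\mathbb C}$ contains a Newhouse domain, and its bifurcation locus has non-empty interior.*
2. *The same holds for $\mathcal H_{d,b}$ for every $d\ge3$ and every $b$ of modulus 1. It holds for $d=2$ when $b$ is moreover close to 1.*
3. *For every $d\ge2$, there is a non-empty open set of dissipative Hénon maps of degree $d$ in which a generic map has infinitely many sinks.*

Item 3 is due to Buzzard for large degrees and is covered by the announcement [ALZ] in general. We include it because we obtain an independent proof. Nothing below relies on [ALZ].

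### 1.3 Outline of proof

The main idea comes from Biebler's work on Lattès maps [B1]. There, an *intersection principle* says that a well-oriented line must meet a ball of a large grid. A *correction principle* says that one can choose among several kinds of balls, so that the orientation does not drift when the argument is repeated at smaller and smaller scales.

We have to intersect two Cantor sets, and no line is available. We arrange that each Cantor set is made of long rows of pieces of relative size about $1/L$, and that their scales are interlaced with ratio about $\sqrt L$. Seen from a piece of one set, a row of the other then looks like a line, and it must meet a piece of the next generation. At the following step the two sets exchange roles. The angle between the rows and the ratio of the scales are corrected at every step. This is section 2. The induction is in the spirit of the recurrent compact sets of Moreira and Yoccoz [MY], adapted to conformal Cantor sets in [AM].

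In sections 3 and 4 we find this geometry for $F_1$, which has a parabolic fixed point. Near that point the orbits follow a Hamiltonian flow whose solutions are elliptic functions. Each time an orbit passes near a pole, its energy jumps by an exponential function of the time. This is a complex form of the separatrix map [C]. The orbit comes back to the pole only if some period is almost real, and this confines the energy to a curve. Each primitive period thus gives one row. The use of near-parabolic passages to obtain large hyperbolic sets goes back to Shishikura [S].

In section 5, renormalization transfers the result from $(F_c)$ to any conservative family. This reduction to the parabolic parameter of the Hénon family is Duarte's strategy. The two non-classical results that we quote are stated in subsection 4.3.

## 2 Tangencies between the leaves of a correcting grid

We write $\mathbb D_r=\{|z|<r\}$. In this section $\nu\ge1$ is a fixed integer, and
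$$B=4\nu+5,\qquad R=4e^B.$$
The constants in $O(\cdot)$ depend only on $\nu$. The number $\varepsilon>0$ is small enough in terms of $\nu$, and $L\ge\varepsilon^{-2}$.

### 2.1 The model

**Definition 2.1.1.** An injective holomorphic map $F$ on an open subset of $\mathbb C^2$ has a *correcting grid* if the following conditions hold.

1. There are an open set $\Sigma$, a biholomorphism $(\xi,y):\Sigma\to\mathbb D_{5B}\times\mathbb D_{e^{5B}}$ and a holomorphic function $x$ on $\Sigma$ such that $|x-y-e^\xi|<\varepsilon$.

2. There is a finite set of *rows* $j$. Each has a *rate* $\kappa_j\in\{e^{-2B}L,\,e^{2B}L\}$ and a holomorphic function $\Omega_j$ on $\mathbb D_{2R}$ with $|\Omega_j'/\kappa_j-1|<\varepsilon$. For each $h\in[-R,R]$ and each of the two rates, some row of that rate satisfies $|\operatorname{Im}\Omega_j(ih)|<\varepsilon\kappa_j$.

3. Let $j$ be a row, $n\in\mathbb Z$, and $z\in\Sigma$ a point with $|\xi(z)|\le4B$ and $|x(z)|\le R+2$. Put
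$$\hat\xi=\xi(z)+i\big(\Omega_j(x(z))+2\pi\nu n\big).$$
If $|\hat\xi|\le4B$, then $n\ge1$, $F^n(z)\in\Sigma$, and
$$|\xi(F^nz)-\hat\xi|<\varepsilon,\qquad |y(F^nz)-x(z)|<\varepsilon/L.$$

Only condition 3 involves $F$, and it concerns finitely many iterates on compact sets. Hence every small holomorphic perturbation of $F$ has a correcting grid with the same data.

A *cell* is a pair $s=(j,n)$ such that $\Omega_j+2\pi\nu n$ has a zero $o_s$ with $|o_s|\le R+1$. This zero is unique, and we call it the *center* of $s$. We put $\kappa_s=\kappa_j$ and $n_s=n$. By condition 2, the centers of the cells of either rate are $O(\varepsilon)$-dense in $\mathbb D_R$, and
$$o_{(j,n-1)}-o_{(j,n)}=\frac{2\pi\nu}{\kappa_j}(1+O(\varepsilon)).\tag{1}$$

An *edge* from $s$ to $s'$ is a triple $a=(s,s',\zeta_a)$ with
$$e^{\zeta_a}=o_{s'}-o_s,\qquad|\zeta_a|\le B+2.$$
Two cells whose centers are at a distance between $1/2$ and $2$ are joined in both directions. So the cells and edges form a finite, strongly connected graph. It does not change when $F$ is perturbed.

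We use *forward paths*, which follow the edges, and *backward paths*, which run against them. Suppose a path crosses an edge $a$ and arrives at a cell of rate $\kappa$. We then put
$$\mu_a=\frac{e^{-\zeta_a}}{i\kappa}.$$
To *slide* $a$ is to replace its arrival cell $(j,n)$ by $(j,n-1)$ on a forward path, or by $(j,n+1)$ on a backward path, and to take the logarithm closest to $\zeta_a$. If the result is an edge, we call it $a^+$. A slide moves $\zeta_a$ and the arrival center by $O(1/L)$.

**Lemma 2.1.2.** *There are holomorphic embeddings $z_s:\mathbb D_{3B}^2\to\Sigma$, one for each cell, and holomorphic functions $\Phi_a=\zeta_a+O(\varepsilon)$ on $\mathbb D_{3B}^2$, one for each edge $a=(s,s',\zeta_a)$, such that*
$$\xi'=\Phi_a(\xi,\xi'')\quad\Longrightarrow\quad F^{n_s}(z_s(\xi,\xi'))=z_{s'}(\xi',\xi'').$$
*On $\mathbb D_{5B/2}^2$ we have*
$$\partial_1\Phi_a=\frac{e^{-\zeta_a}}{i\kappa_s}(1+O(\varepsilon)),\qquad\partial_2\Phi_a=\frac{e^{-\zeta_a}}{i\kappa_{s'}}(1+O(\varepsilon)),\tag{2}$$
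*and, on forward and backward paths alike,*
$$\Phi_{a^+}-\Phi_a=2\pi i\nu\,\mu_a(1+O(\varepsilon)).\tag{3}$$

*Proof.* By Rouché's theorem, $(\xi,x)$ are coordinates on the part of $\Sigma$ where $|\xi|<4B$ and $|x|<2R$. There,
$$y=\mathcal Y(\xi,x)=x-e^\xi+O(\varepsilon).$$

Fix a cell $s$. Each pair $(\xi,\hat\xi)\in\mathbb D_{4B}^2$ determines a value of $x$ near $o_s$, hence a point $z$. It satisfies $\xi(F^{n_s}z)=\hat\xi+O(\varepsilon)$. By Rouché's theorem again, for $(\xi,\xi')\in\mathbb D_{3B}^2$ exactly one such point $z=z_s(\xi,\xi')$ has $\xi(F^{n_s}z)=\xi'$. The functions $x_s=x\circ z_s$ and $y_s=y\circ F^{n_s}\circ z_s$ both have the form
$$o_s+\frac{\xi'-\xi}{i\kappa_s}+O(\varepsilon/L).\tag{4}$$

The equality $F^{n_s}(z_s(\xi,\xi'))=z_{s'}(\xi',\xi'')$ is equivalent to the vanishing of
$$Q=y_s(\xi,\xi')-\mathcal Y\big(\xi',x_{s'}(\xi',\xi'')\big)=e^{\xi'}-e^{\zeta_a}+O(\varepsilon).$$
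This function has a unique zero $\xi'=\Phi_a(\xi,\xi'')$ in the disc $|\xi'-\zeta_a|<1$, and it is $O(\varepsilon)$-close to $\zeta_a$. When $\xi'=\zeta_a+O(\varepsilon)$, the Cauchy estimates give
$$\partial_{\xi'}Q=e^{\zeta_a}+O(\varepsilon),\qquad\partial_\xi Q=-\frac{1+O(\varepsilon)}{i\kappa_s},\qquad\partial_{\xi''}Q=-\frac{1+O(\varepsilon)}{i\kappa_{s'}}.$$
This proves (2). By (1) and (4), a slide changes $Q$ by $-2\pi\nu\kappa^{-1}(1+O(\varepsilon))$, where $\kappa$ is the arrival rate. This proves (3). ∎

### 2.2 Stable and unstable leaves

Consider a bi-infinite path with edges $a_k$ from $s_{k-1}$ to $s_k$. By (2), the equations
$$\xi_k=\Phi_{a_k}(\xi_{k-1},\xi_{k+1})\tag{5}$$
define a contraction on sequences in $\overline{\mathbb D}_{2B}$, so they have a unique solution. The points $z_{s_k}(\xi_k,\xi_{k+1})$ lie on one orbit of $F$. Let $\Lambda$ be the union of all these orbits.

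The set $\Lambda$ is compact. It is transitive because the graph is strongly connected. It is hyperbolic because the derivatives in (5) are $O(1/L)$: the cones $|d\xi_{k+1}|\ge|d\xi_k|$ are preserved and expanded in the future, and the complementary cones in the past.

Let $w=a_1\cdots a_m$ be a forward path from $s_0$. Solve (5) for $1\le k\le m$ with $\xi_0=t$ and $\xi_{m+1}=u$ in $\mathbb D_{2B}$, and write $\xi_1=g_w(t,u)$. We put
$$g_w(t)=g_w(t,0),\qquad r_w=\partial_ug_w(0,0).$$
For a backward path we make the symmetric definitions, with $\xi_1=t$ and $\xi_0=g_w(t,u)$.

**Lemma 2.2.1.** *For forward and backward paths, uniformly on $\mathbb D_{2B}$,*
$$r_{wa}=r_w\mu_a(1+O(\varepsilon)),\qquad g_{wa}-g_w=r_w(\zeta_a+O(\varepsilon)),$$
$$g_{wa^+}-g_{wa}=2\pi i\nu\,r_{wa}(1+O(\varepsilon)).$$

*Proof.* We treat forward paths. We have $\partial_u\xi_k=p_k\,\partial_u\xi_{k+1}$, where
$$p_0=0,\qquad p_k=\frac{\partial_2\Phi_{a_k}}{1-p_{k-1}\partial_1\Phi_{a_k}}=\mu_{a_k}(1+O(\varepsilon)).$$
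Let $\operatorname{osc}$ denote the oscillation over $(t,u)\in\mathbb D_{2B}^2$. By (5),
$$\operatorname{osc}\xi_k\le\tfrac14(\operatorname{osc}\xi_{k-1}+\operatorname{osc}\xi_{k+1}),$$
so $\operatorname{osc}\xi_k=O(2^{-k}+2^{k-m})$. By (2) and the Cauchy estimates, the functions $\log\partial_i\Phi_a$ are $O(\varepsilon)$-Lipschitz on $\mathbb D_{2B}^2$. Hence
$$\operatorname{osc}\log p_k\le O(\varepsilon)(2^{-k}+2^{k-m})+\tfrac12\operatorname{osc}\log p_{k-1},$$
where the last term is absent for $k=1$. Summing over $k$ gives
$$\partial_ug_w=p_1\cdots p_m=r_w(1+O(\varepsilon)).$$
The first formula follows.

Next, $g_{wa}(t)=g_w(t,u_a)$, where $u_a=\zeta_a+O(\varepsilon)$ is the fixed point of $u\mapsto\Phi_a(\xi_m(t,u),0)$. This map is $O(L^{-2})$-Lipschitz, so (3) gives $u_{a^+}-u_a=2\pi i\nu\mu_a(1+O(\varepsilon))$. We obtain the other two formulas by integrating $\partial_ug_w$ along $[0,u_a]$ and $[u_a,u_{a^+}]$. ∎

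Along an infinite path the functions $g_w$ converge exponentially fast. In the chart $z_{s_0}$, the graph of the limit is a local stable manifold of $\Lambda$ for a forward path, and a local unstable manifold for a backward path. In a holomorphic family, all these objects depend holomorphically on the parameter.

### 2.3 Correction principle

We can extend a path while choosing the argument of $\mu_a$ modulo $\pi/2$, choosing the rate, and staying inside the grid.

**Proposition 2.3.1 (Correction principle).** *Let $w$ be a path ending at a center $o$ with $|o|\le R$, and let $\theta\in\mathbb R$. There is $\theta'\equiv\theta\pmod{\pi/2}$ with the following property. Let $|\zeta|\le B$ with $\operatorname{Im}\zeta\equiv\theta'\pmod{2\pi}$, and let $\kappa$ be either rate. Then $w$ can be extended by an edge $a$ with $\zeta_a=\zeta+O(\varepsilon)$, whose arrival cell has rate $\kappa$ and a center of modulus at most $R-e^{-B}/3$.*

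*Proof.* Put $d=e^\zeta$ for a forward path and $d=-e^\zeta$ for a backward path. Choose $\theta'$ so that $d$ makes an angle at most $\pi/4$ with $-o$. Then
$$|o+d|^2\le|o|^2-\sqrt2\,|o||d|+|d|^2.$$
If $|o|\ge2|d|$, this gives $|o+d|\le|o|-0.45|d|$. Otherwise $|o+d|\le3e^B$. In both cases $|o+d|\le R-0.45e^{-B}$. It remains to take a cell of rate $\kappa$ whose center is $O(\varepsilon)$-close to $o+d$. ∎

### 2.4 Intersection principle

Fix a cycle $s_0\to s_1\to s_0$ whose centers lie in $\mathbb D_2$. Let $q\in\Lambda$ be the corresponding periodic point in the cell $s_0$. In this subsection we assume that $F$ has a quadratic homoclinic tangency associated with $q$.

In the chart $z_{s_0}$, write the local stable and unstable manifolds of $q$ as $\xi_1=g_\infty(\xi_0)$ and $\xi_0=h_\infty(\xi_1)$. There is a multiple $N$ of the period of $q$ such that $G=(G_1,G_2)=F^N$ sends a piece of the second graph tangentially to the first.

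For $g,h$ close to $g_\infty,h_\infty$, and for maps close to $F$, the function
$$t\mapsto G_2(h(t),t)-g\big(G_1(h(t),t)\big)$$
has a unique critical point $t_*$ near the tangency, and it is non-degenerate. Let $\Delta(g,h)$ be the critical value. If it vanishes, the two leaves have a quadratic tangency. Its differential is
$$d\Delta(\dot g,\dot h)=-\dot g\big(G_1(h(t_*),t_*)\big)+A\,\dot h(t_*),\qquad A=\partial_1(G_2-g\circ G_1).$$
We have $A\ne0$, because $d(G_2-g\circ G_1)$ is non-zero and vanishes on $(h'(t_*),1)$. We shrink the neighborhoods so that $|A/A_0-1|<\varepsilon$ for a constant $A_0$.

For $k_0$ large, call a path *admissible* if its first $k_0$ edges are those of the itinerary of $q$. Its leaf then lies in these neighborhoods. Put $\rho_w=-r_w$ for a forward path and $\rho_w=A_0r_w$ for a backward path.

If $w$ and $v$ are admissible paths of opposite directions, in either order, we write $\Delta(w,v)$ for the value of $\Delta$ on their leaves. Integrating $d\Delta$ along segments and using Lemma 2.2.1, we obtain
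$$\rho_{wa}=\rho_w\mu_a(1+O(\varepsilon)),\tag{6}$$
$$\Delta(wa,v)-\Delta(w,v)=\rho_w(\zeta_a+O(\varepsilon)),\tag{7}$$
$$\Delta(wa^+,v)-\Delta(wa,v)=2\pi i\nu\,\rho_{wa}(1+O(\varepsilon)).\tag{8}$$
These formulas hold for all maps in a neighborhood $\mathcal U$ of $F$.

**Definition 2.4.1.** Let $(w,v)$ be an ordered pair of admissible paths of opposite directions, and put $\ell=\rho_w/\rho_v$. The pair is *well oriented* if:

1. $|\Delta(w,v)|<4\nu|\rho_w|$;
2. $\big|\log|\ell|-\frac12\log L\big|<4B$, and $\arg\ell$ is at distance less than $1/100$ from $\frac\pi4+\frac\pi2\mathbb Z$;
3. the final centers of $w$ and $v$ have moduli at most $R$ and $R-e^{-B}/4$ respectively, $v$ has more than $k_0$ edges, and its last edge satisfies $|\zeta|\le B+1$.

**Proposition 2.4.2 (Intersection principle).** *Let $(w,v)$ be well oriented for a map in $\mathcal U$. Then there is a well-oriented pair $(v',w')$ such that $w'$ extends $w$ by one edge and $v'$ differs from $v$ at most in its last edge.*

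*Proof. Step 1: choice of a row.* Put $u_0=-\Delta(w,v)/\rho_w$, so that $|u_0|<4\nu$. By (8), sliding the last edge of $v$ moves this point approximately along the real line $u_0+(i/\ell)\mathbb R$.

Apply Proposition 2.3.1 to $w$ with $\theta=\arg\ell+\pi/4$. By item 2, the line contains a point $\zeta$ with $\operatorname{Im}\zeta\equiv\theta'\pmod{2\pi}$ and
$$|\zeta-u_0|\le\frac{\pi}{\sin(\pi/4-1/100)}<5.$$
Thus $|\zeta|\le B$. Take $\kappa=e^{2B}L$ if $|\ell|\ge\sqrt L$, and $\kappa=e^{-2B}L$ otherwise. Let $a$ be the edge given by the proposition, and put
$$\alpha=2\pi i\nu\,\rho_{wa},\qquad\beta=2\pi i\nu\,\rho_v.$$
By (6), $\beta/\alpha=i\kappa e^\zeta\ell^{-1}(1+O(\varepsilon))$. Our choices of $\theta$ and $\kappa$ give
$$\arg\frac\beta\alpha\in\frac\pi4+\frac\pi2\mathbb Z+O(\varepsilon),\qquad\Big|\log\Big|\frac\beta\alpha\Big|-\tfrac12\log L\Big|\le3B+O(\varepsilon).\tag{9}$$

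*Step 2: sliding along the two rows.* For integers $k$ and $l$, let $v_k$ and $w_l$ be obtained by sliding the last edge of $v$ $k$ times and that of $wa$ $l$ times. Negative values mean inverse slides. We restrict to the range
$$|k\beta|\le6|\rho_w|,\qquad|l\alpha|\le\sqrt\varepsilon\,|\rho_w|.\tag{10}$$
There $k=O(\sqrt L)$ and $l=O(\sqrt\varepsilon L)$. So the final center and the last logarithm move by $O(\varepsilon)$ for $v_k$, and by $O(\sqrt\varepsilon)$ for $w_l$.

Consequently all these paths exist, and
$$\rho_{v_k}=\rho_v(1+O(\varepsilon)),\qquad\rho_{w_l}=\rho_{wa}(1+O(\sqrt\varepsilon)).$$
By (9) and Proposition 2.3.1, every pair $(v_k,w_l)$ satisfies items 2 and 3. By (8), the number $\Delta_{k,l}=\Delta(w_l,v_k)$ changes by $\beta(1+O(\varepsilon))$ when $k$ increases by 1. It changes by $\alpha(1+O(\sqrt\varepsilon))$ when $l$ increases by 1.

*Step 3: finding the crossing.* By (7),
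$$\Delta_{0,0}=\rho_w(\zeta-u_0+O(\varepsilon)).$$
The number $\rho_w(\zeta-u_0)$ is a real multiple of $\beta$, and $|\beta|=O(\varepsilon)|\rho_w|$. So there is $k$ with $|k\beta|\le5|\rho_w|$ and $\Delta_{k,0}=O(\varepsilon)|\rho_w|$.

We now improve the indices as long as $|\Delta_{k,l}|\ge0.6|\beta|$. Write $-\Delta_{k,l}=k'\beta+l'\alpha$ with $k',l'$ real. By (9), both terms are $O(|\Delta_{k,l}|)$. Add to $k$ and $l$ the integers nearest to $k'$ and $l'$. Since $|\alpha|=O(\varepsilon)|\beta|$, the new value has modulus at most
$$\tfrac12(|\alpha|+|\beta|)+O(\sqrt\varepsilon)|\Delta_{k,l}|\le0.9\,|\Delta_{k,l}|.$$
The total changes of $k\beta$ and $l\alpha$ are therefore $O(\varepsilon)|\rho_w|$, and we stay in the range (10). The process ends with
$$|\Delta_{k,l}|<0.6|\beta|=1.2\pi\nu|\rho_v|<4\nu|\rho_{v_k}|.$$
This is item 1 for $(v_k,w_l)$. ∎

### 2.5 From one tangency to robust tangencies

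**Proposition 2.5.1.** *Suppose that the Hénon map $F_{c_0}$ has a correcting grid, and that $q$ has a quadratic homoclinic tangency at $c_0$ which is non-persistent in $(F_c)$. Then there are a disc $\mathcal D\ni c_0$, a point $c_*\in\mathcal D$, a ball $V\subset\mathbb C^2$ and $\eta_0>0$ with the following property.*

*Let $(f_\lambda)_{\lambda\in P}$ be a holomorphic family over a connected manifold, and let $c:P\to\mathcal D$ be continuous and onto. Assume that $|f_\lambda-F_{c(\lambda)}|<\eta_0$ on $V$ for all $\lambda$. Then $\{\lambda:|c(\lambda)-c_*|<\eta_0\}$ is a Newhouse domain.*

*Proof.* Choose $V$ containing all the orbit segments used above. Choose $\mathcal D$ so that $F_c\in\mathcal U$ for $c\in\overline{\mathcal D}$. Let $\Delta_\infty(c)$ be the value of $\Delta$ on the two leaves of $q$. It vanishes at $c_0$, but not at some $c'\in\mathcal D$. Increasing $k_0$, we may assume that $\Delta$ vanishes on no pair of admissible leaves, for all maps close to $F_{c'}$.

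*A first well-oriented pair.* In this paragraph the constants may depend on everything except a large integer $k$. Start at $c_0$ with the first $k$ edges of the forward and backward itineraries of $q$.

By Proposition 2.3.1, we can extend both paths by edges with $\operatorname{Re}\zeta_a=O(\varepsilon)$ and different rates. This changes $\log|\ell|$ by $\pm4B+O(\varepsilon)$, with the sign of our choice. After $O(k)$ such steps, $\log|\ell|$ is within $2B+1$ of $\frac12\log L$. One more step, with equal rates, adjusts $\arg\ell$. We get a pair $(w,v)$ of length $O(k)$ which satisfies item 3 of Definition 2.4.1, and item 2 with a margin independent of $k$.

Uniformly on $\mathcal D$, we have $\Delta(w,v)=\Delta_\infty+O(2^{-k})$. The zero of $\Delta_\infty$ at $c_0$ has finite order. By Rouché's theorem, $\Delta(w,v)$ vanishes at a parameter $c_k$ which tends to $c_0$ exponentially fast. By (6), $\log(\ell(c)/\ell(c_0))=O(k)$ on $\mathcal D$. The Schwarz lemma gives $\ell(c_k)/\ell(c_0)\to1$. So for large $k$ the pair is well oriented at $c_*=c_k$.

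*Robust tangencies.* This pair remains well oriented for every map close to $F_{c_*}$. For such a map, apply Proposition 2.4.2 indefinitely. The two paths are extended in turn, and only last edges are ever modified. They therefore converge to infinite admissible paths. Since $\rho_w\to0$, item 1 shows that $\Delta$ vanishes on the limit leaves. This is a quadratic tangency between a stable and an unstable manifold of $\Lambda$.

*Density of homoclinic tangencies.* Take $\eta_0$ small and $\lambda_1$ with $|c(\lambda_1)-c_*|<\eta_0$. The two infinite paths found at $\lambda_1$ define a holomorphic function $\Delta$ on $P$. It vanishes at $\lambda_1$, but not where $c(\lambda)=c'$.

Truncate each path far away and close it into a loop at $s_0$. Repeat this loop so that its total time is a multiple of the period of $q$, and then follow the itinerary of $q$. This gives admissible leaves in $W^s(q)$ and $W^u(q)$ which approximate the given ones uniformly on $P$. By Hurwitz's theorem, they have a non-persistent quadratic tangency at parameters arbitrarily close to $\lambda_1$. ∎

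## 3 Properties of the parabolic Hénon map

In the coordinates defined by $X=1+6u$ and $Y=1+6(u-v)$, the map $F_1$ becomes
$$F(u,v)=(u+v+6u^2,\;v+6u^2).$$
Its orbits satisfy $u_{n+1}-2u_n+u_{n-1}=6u_n^2$.

### 3.1 Time and energy

Give weight 2 to $u$ and weight 3 to $v$. On formal series, $F^*-\mathrm{id}$ raises the weight by at least 1. So $\log F^*$ is a well-defined formal vector field. Its flow has coefficients polynomial in time and preserves area at integer times, hence at all times. The field is therefore Hamiltonian.

Truncating its Hamiltonian, we get a polynomial
$$H=\tfrac12v^2-2u^3+(\text{terms of weight}\ge7).$$
If the truncation is long enough, the flow $\phi^t$ of $\dot u=H_v$, $\dot v=-H_u$ satisfies
$$F^{\pm1}=\phi^{\pm1}+O(\|(u,v)\|^{20}).\tag{11}$$

**Lemma 3.1.1.** *There are $R_0,\eta>0$ and coordinates $(t,E)$ on an open subset of $\mathbb C^2$, ranging over*
$$\mathcal V=\{|t|>R_0,\ -\tfrac\pi4<\arg t<\tfrac{5\pi}4,\ |E|<\eta|t|^{-6}\},$$
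*in which $H=E$, $\phi^s(t,E)=(t+s,E)$ and $(u,v)=O(|t|^{-2})$. Moreover,*
$$F^{\pm1}(t,E)=(t\pm1,E)+O(|t|^{-20}),\tag{12}$$
*and the first derivatives of the remainder satisfy the same bound.*

*Proof.* Write $u=p\sigma^{-2}$ and $v=-2p\sigma^{-3}$, so that $\sigma=-2u/v$. Then
$$\sigma^6H=2p^2-2p^3+O(1/\sigma)$$
is a polynomial in $p$ and $1/\sigma$. By the implicit function theorem at $p=1$, the equation $H=E$ defines $p$ as a holomorphic function of $(1/\sigma,\sigma^6E)$ near $(0,0)$.

Along the flow, $\dot\sigma=3p-2+O(1/\sigma)$. Thus $1/\dot\sigma$ is a convergent power series in $1/\sigma$ and $\sigma^6E$, with constant term 1. Integrating it term by term in $\sigma$, on a sector of opening less than $2\pi$, gives
$$t=\sigma+O(\log|\sigma|+|\sigma^7E|).\tag{13}$$
Since $\partial t/\partial\sigma$ is close to 1, $(t,E)$ are coordinates. We choose $R_0$ and $\eta$ so that they extend to a larger domain of the same shape as $\mathcal V$.

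The error in (11) is $O(|t|^{-40})$. It changes $\sigma$ by $O(|t|^{-36})$ and $E$ by $O(|t|^{-40})$. As $\partial t/\partial E=O(|t|^7)$, it changes $t$ by $O(|t|^{-33})$. The Cauchy estimates cost at most a factor $O(|t|^6)$. This proves (12). ∎

### 3.2 Splitting of the parabolic curves

Gelfreich and Sauzin [GS] studied the following two curves and their splitting in much greater depth. We prove directly the little that we need.

For $|\tau|$ large, define in the coordinates $(t,E)$
$$\gamma^+(\tau)=\lim_{n\to\infty}F^{-n}(\tau+n,0)\qquad(-\tfrac\pi6<\arg\tau<\tfrac{5\pi}6),$$
$$\gamma^-(\tau)=\lim_{n\to\infty}F^{n}(\tau-n,0)\qquad(\tfrac\pi6<\arg\tau<\tfrac{7\pi}6).$$
In these sectors $\sum_{k\ge0}|\tau\pm k|^{-20}=O(|\tau|^{-19})$. So by (12) the orbit segments stay in $\mathcal V$, the products of the derivatives along them are bounded, and the limits exist. They satisfy
$$\gamma^\pm(\tau)=(\tau,0)+O(|\tau|^{-19}),\qquad F(\gamma^\pm(\tau))=\gamma^\pm(\tau+1).$$

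Over slightly smaller sectors these curves are graphs $E=g^\pm(t)=O(|t|^{-19})$. Put $N^\pm=E-g^\pm(t)$. The function $N^\pm\circ F$ vanishes on the graph of $g^\pm$, and its derivative in $E$ is $1+O(|t|^{-20})$. Hence
$$N^\pm\circ F=N^\pm\cdot\big(1+O(|t|^{-20})\big),\tag{14}$$
where the last factor is holomorphic.

**Lemma 3.2.1.** *The functions $g^+$ and $g^-$ do not coincide on any open set.*

*Proof.* The argument is of the kind used for invariant manifolds of saddles in [BLS]. By the functional equation, $\gamma^\pm$ extend to injective holomorphic immersions $\mathbb C\to\mathbb C^2$. Let $W$ be the open set of points near which $\gamma^-=\gamma^+\circ h$ for a holomorphic function $h$. By injectivity, $h$ is well defined on $W$. Suppose that $W\ne\emptyset$.

Points of $\gamma^-(W)$ have bounded full orbits. On such an orbit, $M=\sup|u_n|$ satisfies $6M^2\le4M$. So $\gamma^-$ is bounded on $W$, and $\overline W\ne\mathbb C$ by Liouville's theorem.

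The function $h$ tends to infinity at every point $\tau_0\in\partial W$. Otherwise, small embedded discs of the two curves would have intersection points accumulating at $\gamma^-(\tau_0)$. They would then coincide near that point, and $\tau_0$ would belong to $W$.

Near a boundary point of $\overline W$, extend $1/h$ by 0 outside $W$. The extension is continuous, and holomorphic where it does not vanish. By Radó's theorem it is holomorphic. But it vanishes on an open set without vanishing identically, a contradiction. ∎

**Proposition 3.2.2.** *There are an integer $\nu\ge1$ and $\Theta\ne0$ such that*
$$g^-(t)-g^+(t)=\Theta e^{2\pi i\nu t}(1+o(1))$$
*as $\operatorname{Im}t\to+\infty$ with $\operatorname{Re}t$ bounded.*

*Proof.* Put $\varphi=N^+\circ\gamma^-$, on a vertical half-strip of any fixed width which starts high enough. By (14), $\varphi(\tau+1)=e^{k(\tau)}\varphi(\tau)$, with $k$ holomorphic and $k=O(|\tau|^{-20})$. Set
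$$\psi(\tau)=\int\frac{k(z)\,dz}{e^{2\pi i(z-\tau)}-1}.$$
The path starts at a fixed point $iR_1$ with $R_1$ large, goes horizontally to the line $\operatorname{Re}z=\operatorname{Re}\tau-\frac12$, and follows this line upwards.

For $\operatorname{Im}\tau>R_1+1$, the function $\psi$ is holomorphic, and the residue formula gives $\psi(\tau+1)-\psi(\tau)=k(\tau)$. By dominated convergence, $\psi\to0$ as $\operatorname{Im}\tau\to+\infty$.

Thus $\varphi e^{-\psi}$ is 1-periodic and tends to 0. It is not identically zero, by Lemma 3.2.1. So it is equivalent to its first non-zero Fourier term $\Theta e^{2\pi i\nu\tau}$, with $\nu\ge1$. Finally, $\varphi(\tau)=(g^--g^+)(t)$ for $t=t(\gamma^-(\tau))=\tau+o(1)$. ∎

### 3.3 Periods

Let $\wp_I$ be the Weierstrass function with $\wp_I'^2=4\wp_I^3+2I$. Let $\Gamma$ be the period lattice of $\wp_1$. For $I$ near 1, the period lattice of $\wp_I$ is $I^{-1/6}\Gamma$.

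Fix $T_0>0$ such that $8(2T_0)^6<\eta$ and such that every non-zero element of $\Gamma$ has modulus greater than $4T_0$. Until the end of subsection 4.2, $o(1)$ refers to a parameter $\delta\to0^+$.

**Lemma 3.3.1.** *Let $\omega$ be a primitive vector of $\Gamma$ with $|\arg\omega|<1/10$. There are holomorphic functions $\omega_\delta$ on $\{|I-1|<1/10\}$, converging uniformly to $\omega I^{-1/6}$, with the following property. Suppose that $|I-1|<1/20$, $k\in\mathbb Z$ and*
$$\delta t=T_0+o(1),\qquad\delta(t+k)-\omega_\delta(I)=-T_0+o(1).$$
*Then, for small $\delta$, we have $k>0$ and*
$$F^k(t,\delta^6I)=\Big(t+k-\frac{\omega_\delta(I)}\delta+O(\delta),\ \ \delta^6\big(I+O(\delta^2)\big)\Big).$$

*Proof.* Rescale by $(U,V)=(\delta^{-2}u,\delta^{-3}v)$ and $(T,I)=(\delta t,\delta^{-6}E)$. The rescaled Hamiltonian converges locally uniformly to $\frac12V^2-2U^3$. By the termwise construction of (13), the rescaled chart converges to $(T,I)\mapsto(\wp_I(T),\wp_I'(T))$ near $T=\pm T_0$.

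Since $\omega$ is primitive, the open segment from 0 to $\omega I^{-1/6}$ contains no pole of $\wp_I$. Join $T_0$ to $\omega I^{-1/6}-T_0$ by following this segment, with a short arc of radius $T_0$ at each end.

Along this path the limit flow carries the point $(T_0,I)$ to $(-T_0,I)$. By continuous dependence and conservation of energy, the rescaled flow carries it to $(-T_0+o(1),I)$. Define $\omega_\delta(I)$ by writing this last time coordinate as $\omega I^{-1/6}-T_0-\omega_\delta(I)$. Along nearby paths, the flow for time $S$ then sends $(T,I)$ to $(T+S-\omega_\delta(I),I)$.

Under the hypotheses, $\delta k=\omega I^{-1/6}-2T_0+o(1)$. So $\omega I^{-1/6}$ is almost real, $k$ is positive, and the real time interval of length $\delta k$ is one of these nearby paths. The trajectory stays in a fixed compact set of the $(U,V)$-plane.

On that set, by (11), the rescaled map $F$ differs from the flow at time $\delta$ by $O(\delta^{37})$. This flow map is $(1+O(\delta))$-Lipschitz. So the error after $k=O(1/\delta)$ steps is $O(\delta^{36})$. ∎

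## 4 Perturbations of the parabolic Hénon map

### 4.1 Fixing the constants

We make the following choices, in this order.

1. The integer $\nu$ is given by Proposition 3.2.2. It determines $B$, $R$ and a suitable $\varepsilon$ in section 2.

2. We fix $\chi>0$ with $\chi e^{6B}<\varepsilon/100$.

3. The primitive vectors of $\Gamma$, divided by $M$, become dense in $\mathbb C$ as $M\to\infty$. So we can fix $M$ such that, for each $h\in[-R,R]$ and each sign, some primitive $\omega\in\Gamma$ satisfies
$$\Big|\frac{\omega}{Me^{\pm2B}}-(1+i\chi h)^{1/6}\Big|<\frac{\varepsilon\chi}{100}.\tag{15}$$
The finitely many primitive vectors which satisfy one of these inequalities will be the rows.

4. Finally $\delta$ is small. We put
$$L=\frac{\pi\nu\chi M}{3\delta},\qquad m=\lfloor T_0/\delta\rfloor,$$
and we choose $t_\delta$ with $|\operatorname{Re}t_\delta|\le1$ and $\Theta e^{2\pi i\nu t_\delta}=\chi\delta^6$. Its imaginary part is positive and of order $\log(1/\delta)$.

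### 4.2 Creating a correcting grid

**Proposition 4.2.1.** *The map $F_1$ has a correcting grid. Hence so does $F_c$ for every $c$ close to 1.*

*Proof.* We check the three conditions of Definition 2.1.1 for small $\delta$, after a preliminary remark.

*Passing near the pole.* Consider an orbit segment of length $m$ which has a point with $|N^+|\le3\delta^6$, and whose time coordinate runs from $t_\delta+O(1)$ to $t_\delta+m+O(1)$. Along it, $|t|\le2T_0/\delta$ and $\sum|t|^{-20}=o(1)$. By induction, using (12), (14) and the choice of $T_0$, we have at each step
$$|E|\le4\delta^6+O(|t|^{-19})<\eta|t|^{-6}.$$
So the segment stays in $\mathcal V$, the time advances by $m+o(1)$, and $N^+$ is multiplied by $1+o(1)$. The same holds for $N^-$ on a segment from $t_\delta-m+O(1)$ to $t_\delta+O(1)$, followed in either direction. At the far ends of these segments, $g^\pm=O(\delta^{19})$.

*Condition 1.* Put
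$$\xi=2\pi i\nu(t-t_\delta),\qquad\Sigma_0=\{|\xi|<6B,\ |N^-|<2\delta^6\}.$$
By Proposition 3.2.2, on $\Sigma_0$ we have
$$N^+-N^-=\chi\delta^6(e^\xi+o(1)).$$
In particular $|N^+|<3\delta^6$ there. Define $x$ and $y$ on $\Sigma_0$ as the normalized outgoing and incoming energies:
$$H\circ F^m=\delta^6(1+\chi x),\qquad H\circ F^{-m}=\delta^6(1+\chi y).$$
By the preliminary remark,
$$1+\chi x=\delta^{-6}N^++o(1),\qquad1+\chi y=\delta^{-6}N^-+o(1).$$
Hence $x-y=e^\xi+o(1)$. Let $\Sigma$ be the part of $\Sigma_0$ where $|\xi|<5B$ and $|y|<e^{5B}$. By Rouché's theorem, $(\xi,y)$ maps it biholomorphically onto the required bidisc.

*Condition 2.* To a row $\omega$ we give the rate $\kappa=e^{\pm2B}L$, with the sign of (15), and the function
$$\Omega(x)=-\frac{2\pi\nu}\delta\,\omega_\delta(1+\chi x).$$
As $\delta\to0$, the quotient $\Omega/\kappa$ converges on $\mathbb D_{3R}$ to
$$-\frac6\chi\cdot\frac{\omega}{Me^{\pm2B}}\,(1+\chi x)^{-1/6}.$$
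By (15) and the choice of $\chi$, the derivative of this limit is within $\varepsilon/2$ of 1. Its imaginary part at $x=ih$ has modulus less than $\varepsilon/2$.

*Condition 3.* Let $z$, $n$ and $\hat\xi$ be as in that condition. Put
$$I=1+\chi x(z),\qquad\hat t=t(z)+n-\omega_\delta(I)/\delta.$$
Then $\hat\xi=2\pi i\nu(\hat t-t_\delta)$, so $\hat t-t_\delta$ is bounded. The point $F^mz$ has coordinates $(t(z)+m+o(1),\,\delta^6I)$. Lemma 3.3.1 applies to it with $k=n-2m$. Hence $n>2m$ and
$$F^{n-m}z=\big(\hat t-m+o(1),\ \delta^6(I+O(\delta^2))\big).$$

By the preliminary remark, $F^nz$ has time coordinate $\hat t+o(1)$ and satisfies $N^-=\delta^6(I+o(1))$. So it lies in $\Sigma_0$, and $\xi(F^nz)=\hat\xi+o(1)$. By the definition of $y$,
$$1+\chi\,y(F^nz)=\delta^{-6}H(F^{n-m}z)=I+O(\delta^2).$$
Thus $y(F^nz)-x(z)=o(1/L)$, and $F^nz\in\Sigma$. ∎

### 4.3 Creating a tangency

We use the following two published results.

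**Theorem 4.3.1 (Duarte [Du]).** *There are real parameters $c$ arbitrarily close to 1 at which $F_c$ has a saddle with a quadratic homoclinic tangency, unfolding generically with $c$.*

Duarte writes the family as $(x,y)\mapsto(y,-x+a-y^2)$, which corresponds to $c=-a$. He proves more, namely that intervals of real parameters with persistent, generically unfolding tangencies accumulate at $a=-1$. Since the family is analytic, such a tangency is also quadratic and non-persistent in the complex sense.

**Theorem 4.3.2 (Bedford, Lyubich, Smillie [BLS, §9]).** *If $p$ and $q$ are saddle periodic points of a complex Hénon map, then $W^s(p)$ and $W^u(q)$ have a transverse intersection.*

**Proposition 4.3.3.** *Some parameter $c_0$ satisfies the hypotheses of Proposition 2.5.1.*

*Proof.* Fix the grid of Proposition 4.2.1 and its periodic point $q$. They persist on a neighborhood of $c=1$. By Theorem 4.3.1, this neighborhood contains a parameter $c_1$ at which a saddle $p$ has a non-persistent quadratic homoclinic tangency.

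By Theorem 4.3.2, at $c_1$ the manifold $W^u(q)$ meets $W^s(p)$ transversally, and $W^s(q)$ meets $W^u(p)$ transversally. These intersections persist for $c$ near $c_1$. The inclination lemma gives discs in $W^u(q)$ and $W^s(q)$, depending holomorphically on $c$, which converge uniformly to the two pieces of $W^u(p)$ and $W^s(p)$ involved in the tangency.

As in subsection 2.4, tangencies between these discs are the zeros of a holomorphic critical value. These critical values converge to that of $p$, which has an isolated zero at $c_1$. Hurwitz's theorem gives the required $c_0$ near $c_1$. ∎

## 5 Proof of the main result

We need a holomorphic form of the usual renormalization near a tangency. See [MR] for real area-preserving maps, and [G] for the creation of sinks in the complex setting.

**Lemma 5.0.1.** *Let $(f_\lambda)$ be a holomorphic family with $f_\lambda^*\varpi=b(\lambda)\varpi$. Assume either that $b$ is a constant of modulus 1, and put $J=1$, or that $|b|<1$, and put $J=0$. Suppose there is a non-persistent quadratic homoclinic tangency at $\lambda_0$.*

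*Let $\mathcal D$ be a disc, $V\subset\mathbb C^2$ a ball and $\eta_0>0$. Then every neighborhood of $\lambda_0$ contains a connected open set $P$ with a holomorphic surjection $c:P\to\mathcal D$ such that, in coordinates depending holomorphically on $\lambda\in P$, a fixed iterate of $f_\lambda$ is $\eta_0$-close on $V$ to*
$$(X,Y)\mapsto(X^2+c(\lambda)-JY,\;X).$$

*Proof.* Passing to an iterate, we assume that the saddle is fixed. Let $\sigma$ and $\tau$ be its unstable and stable multipliers, so that $\sigma\tau=b$.

*The passage near the saddle.* Straighten the two invariant manifolds and linearize the map on them. Then
$$f(z,w)=\big(\sigma z\,A(z,w),\ \tau w\,A'(z,w)\big),\qquad A(z,0)=A'(0,w)=1.$$
Now multiply the coordinate $z$ by $\prod_{k\ge0}A(0,\tau^kw)$, and divide $w$ by $\prod_{k\ge1}A'(\sigma^{-k}z,0)$. In the new coordinates, $A$ and $A'$ are both $1+O(zw)$.

For $(z,w)$ in a small fixed bidisc, the product of the two coordinates remains $O(|\sigma|^{-n})$ along the first $n$ iterates of $(\sigma^{-n}z,w)$. So we can write
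$$f^n(\sigma^{-n}z,w)=(\tilde z,\tau^n\tilde w),\qquad(\tilde z,\tilde w)=\Psi_n(z,w)=(z,w)+O(n|\sigma|^{-n}).$$

*The return map.* Let $G=f^N$ send a piece of the $z$-axis tangentially to the $w$-axis at $\lambda_0$, both pieces lying in the bidisc. Let $z_*(\lambda)$ be the critical point of $G_1(\cdot,0)$, and write $G(z_*,0)=(\Delta,w_*)$. Then $\Delta(\lambda_0)=0$ and $\Delta\not\equiv0$.

Define $z_n$ and $w_n$ by $\Psi_n(z_n,w_*)=(z_*,w_n)$. Give the point $(\sigma^{-n}z,w)$ the coordinates $(X,Y)$ determined by
$$\Psi_n(z,w)=(z_*+\sigma^{-n}X,\ w_n+\sigma^{-n}Y).$$
Write its image under $f^{n+N}$ as $(\sigma^{-n}z',w')$. For bounded $(X,Y)$ and $n\to\infty$, Taylor's formula gives
$$\sigma^n(z'-z_n)=C_n+A_1X^2+b^n(A_2X+A_3Y)+o(1),$$
$$\sigma^n(w'-w_*)=A_4X+b^nA_5+o(1).$$
Here
$$C_n=\sigma^{2n}G_1(z_*,\tau^nw_n)-\sigma^nz_n,$$
and the $A_i$ are holomorphic in $\lambda$ and independent of $n$. We have $A_1=\frac12\partial_1^2G_1\ne0$ because the tangency is quadratic. We have $A_4=\partial_1G_2\ne0$ because $G$ is invertible.

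Since $D\Psi_n\to\mathrm{id}$, these expressions are the coordinates of the image, up to $o(1)$, wherever $C_n$ is bounded. In these coordinates $\varpi$ is asymptotically a constant multiple of $dX\wedge dY$. So the Jacobian of the return map is $b^{n+N}(1+o(1))$.

Let $n\to\infty$ along a sequence with $b^{n+N}\to J$. After affine changes of $X$ and of $Y$, with bounded coefficients, the return map becomes
$$(X^2+c_n(\lambda)-JY,\;X)+o(1),$$
where $c_n=A_1C_n+O(1)$ is holomorphic in $\lambda$.

*The parameters.* We have $\sigma^{-2n}c_n\to A_1\Delta$ uniformly near $\lambda_0$. Take a small closed parameter disc through $\lambda_0$ on which $\Delta$ vanishes only at $\lambda_0$. By Rouché's theorem, for large $n$ the set $c_n^{-1}(\mathcal D)$ meets this disc and stays away from its boundary. Each component of the intersection is therefore mapped properly onto $\mathcal D$. Let $P$ be the component of $c_n^{-1}(\mathcal D)$, in a small neighborhood of $\lambda_0$, which contains one of them. ∎

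*Proof of the Theorem.* By Proposition 4.3.3, we can take $\mathcal D$, $V$ and $\eta_0$ as in Proposition 2.5.1. Apply Lemma 5.0.1 with $J=1$ and these data. Every neighborhood of the given parameter then contains a Newhouse domain for the return maps. This is also a Newhouse domain for $(f_\lambda)$, since the iterates of a transitive hyperbolic set of a return map form a transitive hyperbolic set of $f_\lambda$. The union of these domains proves the first assertion.

It remains to show that a Newhouse domain lies in the bifurcation locus. By density, it suffices to treat a parameter with a non-persistent quadratic homoclinic tangency. Apply Lemma 5.0.1 with a small disc $\mathcal D$ centered at 0 and a very small $\eta_0$.

For $c\in\mathcal D$, the map $F_c$ has a simple fixed point with trace $2(1-\sqrt{1-c})$. The return map has a fixed point nearby. Its Jacobian $b'$ is constant, has modulus 1 and is close to 1. On the connected set $P$, the function $\operatorname{trace}/\sqrt{b'}$ is small, and its imaginary part takes both signs. So it is non-constant and takes a value in $(-2,2)$. At that parameter both multipliers have modulus 1. ∎

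*Proof of the Corollary.* Item 1 follows from Theorem 4.3.1 and the Theorem.

Proposition 2.5.1 also applies to the maps $(X^2+c+r(X)-bY,\,X)$, where $c\in\mathcal D$, $b$ is close to 1, and $r$ is a polynomial of degree $d$ with small coefficients. Keeping $b$ fixed, we obtain item 2 for $d=2$.

Letting $b$ vary, we obtain a Newhouse domain among the dissipative Hénon maps of degree $d$. Apply Lemma 5.0.1 in this domain, with $J=0$ and $\mathcal D$ a small disc centered at 0. Near each tangency we find a map with a sink whose orbit passes arbitrarily close to the saddle. This sink is distinct from any finite number of sinks already present. By induction, the maps with at least $k$ sinks are open and dense in the domain for every $k$. Baire's theorem gives item 3.

Finally, let $d\ge3$ and $|b|=1$. It suffices to find one non-persistent quadratic homoclinic tangency in $\mathcal H_{d,b}$. Take
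$$p(X)=KX^2(X^{d-2}-1)+\lambda,$$
with $K$ large and $|\lambda-1-b|\le1$. Orbits satisfy $X_{n+1}+bX_{n-1}=p(X_n)$. For $X_{n\pm1}\in\mathbb D_2$, this equation has a solution $X_n=1+O(1/K)$, whose derivatives in $X_{n\pm1}$ are $O(1/K)$.

As in subsection 2.2, there is a saddle fixed point near $(1,1)$. Its local stable and unstable manifolds are graphs $X_1=g(X_0)$ and $X_{-1}=h(X_0)$ over $\mathbb D_2$, with $g,h=1+O(1/K)$. Double zeros of $p-g-bh$ give quadratic homoclinic tangencies. This function has a non-degenerate critical point near 0, with critical value
$$\lambda-1-b+O(1/K).$$
By Rouché's theorem the critical value vanishes for some $\lambda$, and it does not vanish identically. The Theorem now gives item 2. ∎
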